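\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\wri}{\mathrm{wr}}

\begin{document}

\title[Functoriality of the Knot Floer Cube Spectral Sequence]{Functoriality of the Spectral Sequence from HOMFLY-PT Homology to Knot Floer Homology}
\author{Claude}
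\date{Autonomous unpublished manuscript}

\begin{abstract}
Dowlin showed that the pages $E_r$, $r\ge 2$, of the spectral sequence coming from the oriented cube of resolutions for knot Floer homology are knot invariants up to isomorphism. We prove that this spectral sequence is a functor on the category of knots and connected cobordisms in $S^3\times[0,1]$. Its $E_2$ page is HOMFLY-PT homology, and the maps there are determined by the Khovanov--Rozansky $\gl_N$ cobordism maps for large $N$. The maps on $E_\infty$ are the associated graded maps of the cobordism maps of Juh\'asz and Zemke. In particular, knot Floer homology carries a canonical third filtration. Coefficients are in $\Z_2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the effect of knot cobordisms on the relationship between HOMFLY-PT homology and knot Floer homology. We work over $\F=\Z_2$ throughout.

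Dunfield, Gukov and Rasmussen \cite{DGR} predicted that the first theory reduces to the second, and Manolescu \cite{Man} proposed a mechanism. He removed the twisted coefficients from the cube of resolutions of Ozsv\'ath and Szab\'o \cite{OS}, and conjectured that the resulting spectral sequence $E^F_r(D)$ has the middle HOMFLY-PT homology $H_H(D)$ as its second page. Dowlin compared the two theories at each vertex of the cube in \cite{D1}, and then proved the following.

\begin{thm}[{\cite[Theorem 1.3]{D2}}]\label{dowlin}
For a braid diagram $D$ of a knot $K$, the isomorphism class of each triply graded page $E_r^F(D)$ with $r\ge2$ depends only on $K$. The page $E_2^F(D)$ categorifies the HOMFLY-PT polynomial, and the spectral sequence converges to $\HFK^-(K)$.
\end{thm}

Since then, Beliakova, Putyra, Robert and Wagner \cite{BPRW} have connected the two theories in characteristic zero by two successive spectral sequences. Dowlin \cite{D3} has also constructed a spectral sequence from Khovanov homology to knot Floer homology. These results compare groups. However, cobordisms induce maps both on $\gl_N$ homology \cite{ETW,MWW} and on knot Floer homology \cite{Juh,Zem}, and one would like to compare the maps. Baldwin, Hedden and Lobb \cite{BHL} proved functoriality for a class of spectral sequences which begin at Khovanov homology. We prove it for $E^F_r$, and we identify the maps at both ends.

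A \emph{cobordism} between knots will mean a smooth, oriented, connected surface in $S^3\times[0,1]$. We use the triple grading $(M,A,gr_{cube})$, normalized as in \cite{D2}.

\begin{thm}\label{main}
Let $D$ and $D'$ be braid diagrams of knots. Each cobordism $\Sigma$ of genus $g$ from $D$ to $D'$ induces a morphism of spectral sequences of $\F[U]$-modules
\[ E_r(\Sigma)\colon E^F_r(D)\longrightarrow E^F_r(D'),\qquad r\ge2, \]
of degree $(0,g,g)$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $E_r(\Sigma)$ depends only on the isotopy class of $\Sigma$ relative to its boundary. Product cobordisms induce the identity, and $E_r(\Sigma'\circ\Sigma)=E_r(\Sigma')E_r(\Sigma)$.
\item $E_2^F(D)\cong H_H(D)$, and $E_r(\Sigma)$ is determined by $g$ and the maps that $\Sigma$ induces on $\gl_N$ homology for large $N$.
\end{enumerate}
The same holds for the reduced spectral sequence, which runs from $\overline H_H(D)$ to $\widehat{\HFK}(K)$.
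\end{thm}

Applied to traces of isotopies, this makes the isomorphisms of Theorem \ref{dowlin} natural. Part (b) includes Manolescu's prediction for the second page, which we establish as a step toward (a).

Now let $\gamma\subset\Sigma$ be an arc joining a basepoint of $K$ to a basepoint of $K'$. Let $F_{\Sigma,\gamma}$ be Zemke's map \cite{Zem} for the decoration whose $\mathbf w$-region is a neighborhood of $\gamma$. On $\widehat{\HFK}$ it agrees with Juh\'asz's map \cite{Juh,JZ}. Write $\cF^m\HFK^-(K)$ for the classes represented in cube gradings at least $m$.

\begin{thm}\label{zemke}
For every $\Sigma$ and $\gamma$,
\[ F_{\Sigma,\gamma}\big(\cF^m\HFK^-(K)\big)\subset \cF^{m+g}\HFK^-(K'), \]
and the associated graded map is $E_\infty(\Sigma)$. The same holds for $\widehat{\HFK}$.
\end{thm}

Thus $\cF$ is a canonical filtration of knot Floer homology, preserved by all orientation-preserving diffeomorphisms of based knots. The leading term of $F_{\Sigma,\gamma}$ does not depend on $\gamma$, and it is governed by Khovanov--Rozansky homology:

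\begin{cor}\label{compare}
If two cobordisms $\Sigma,\Sigma'$ of genus $g$ from $K$ to $K'$ induce the same map on $\gl_N$ homology for all large $N$, then $F_{\Sigma,\gamma}+F_{\Sigma',\gamma'}$ maps $\cF^m$ into $\cF^{m+g+1}$, for all $m$, $\gamma$ and $\gamma'$.
\end{cor}

\begin{cor}\label{ribbon}
If there is a ribbon concordance from $K$ to $K'$, then the spectral sequence of $K$ is a direct summand of that of $K'$ from the second page on. In each triple grading, the rank of every differential for $K'$ is at least its rank for $K$. In particular,
\[ \dim\overline H_H(K')-\dim\widehat{\HFK}(K')\ \ge\ \dim\overline H_H(K)-\dim\widehat{\HFK}(K). \]
\end{cor}

We do not treat integer coefficients, other decorations, or cobordisms whose ends have several components.

Section 2 collects background on the three homology theories involved. Section 3 gives algebraic conditions under which a spectral sequence beginning at HOMFLY-PT homology is functorial, and Section 4 verifies them for the knot Floer cube. Section 5 makes the comparison with Zemke's maps.

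\section{Background}

\subsection{HOMFLY-PT Homology}\label{homfly}

Let $R=\F[x_1,\dots,x_n]$ and $B_k=R\otimes_{R^k}R$, where $R^k$ consists of the polynomials symmetric in $x_k$ and $x_{k+1}$. Let $\cS_n$ be the category of finite direct sums of shifted tensor products of the $B_k$, with bimodule maps of all degrees. On a bimodule, $x_k$ denotes the left action and $x_k'$ the right action. Adding a strand sends $B$ to $B\sqcup1=B[y]$, where $y=x_{n+1}=x'_{n+1}$. Up to shifts, distant $B_k$ commute and
\begin{equation}\label{moy}
B_kB_k\cong B_k\oplus B_k,\qquad B_kB_{k+1}B_k\oplus B_{k+1}\cong B_{k+1}B_kB_{k+1}\oplus B_k .
\end{equation}

The \emph{unzip} map $B_k\to R$ sends $1$ to $1$. The \emph{zip} map $R\to B_k$ sends $1$ to $z=x_k+x'_{k+1}=x_k'+x_{k+1}$. To $\sigma_k$ and $\sigma_k^{-1}$ we assign the complexes $B_k\to R$ and $R\to B_k$, and to a braid word $D$ their tensor product $\cB(D)$. These complexes satisfy the braid relations up to homotopy \cite{EKr,Kra}. Let $i$ be the cube grading, with $R$ in degree $0$. Let $p$ be the polynomial grading, with $p(x_k)=1$ and with $B_k$ shifted so that the differential $d$ preserves $p$.

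The summand of $\cB(D)$ at a complete resolution is the polynomial ring on the edges $U_e$ of the open braid, modulo elements $Q(v)$ and $L(v)$. Here $Q(v)$ is the product of the incoming edges at a vertex $v$ plus the product of the outgoing edges. For $4$-valent $v$, the element $L(v)$ is the sum of the four edges. At a crossing, $z$ is the sum of the two edges on either strand. The zip or unzip map $h$ which runs opposite to $d$ there commutes with all edge variables, and
\begin{equation}\label{slide}
h^2=0,\qquad dh+hd=z.
\end{equation}

The Hochschild homology $\HH(B)$ is the homology of $B\otimes\Lambda[\theta_1,\dots,\theta_n]$ with $\partial\theta_k=x_k+x_k'$. We write $j$ for the exterior degree and set $p(\theta_k)=0$. The unreduced HOMFLY-PT homology is $\widetilde H_H(D)=H_*(\HH(\cB(D)),d)$; see \cite{Kh,Kra}. The cycle $\omega_0=\sum\theta_k$ splits off an exterior factor, and the middle homology is $H_H(D)=\omega_0\widetilde H_H(D)$.

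For a knot, all edge variables act on $\widetilde H_H(D)$ as a single operator $U$, by \eqref{slide}. The substitution $x_k\mapsto x_k+1$ conjugates $U$ to $U+1$, which is injective on a graded module. Hence $\widetilde H_H(D)$ is a finitely generated free $\F[U]$-module. The reduced homology is $\overline H_H(D)=H_H(D)/U$.

\subsection{Rotation}\label{rotation}

Let $\K$ be the fraction field of $R$. For $B\in\cS_n$ we have $\K\otimes_RB=\bigoplus_{w}B^w$, where $w$ runs over permutations and $x_k'=x_{w(k)}$ on $B^w$. Only the identity contributes to Hochschild homology, so localization gives a natural map
\[ \rho\colon \HH(B)\longrightarrow \Gamma(B):=B^{\mathrm{id}}\otimes\Lambda[\theta_1,\dots,\theta_n]. \]

Let $B'$ be a second bimodule, with variables $y_k,y_k'$. Form the Koszul complex on $B\otimes_\F B'$ with $\partial\theta_k=x_k+y_k'$ and $\partial\phi_k=y_k+x_k'$. Setting $\phi=0$ and $y=x'$ is a quasi-isomorphism onto the complex computing $\HH(BB')$. Setting $\theta=0$ and $x=y'$ is one onto the complex computing $\HH(B'B)$. This defines a natural isomorphism
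\[ \rot\colon \HH(BB')\longrightarrow\HH(B'B). \]
On $B^w\otimes_\F (B')^{w^{-1}}$ the elements $\theta_k+\phi_{w^{-1}(k)}$ are cycles. So on the corresponding summand of $\Gamma(BB')$, rotation is
\begin{equation}\label{genrot}
(b\otimes b')\prod_{k\in I}\theta_k\longmapsto (b'\otimes b)\prod_{k\in I}\theta_{w^{-1}(k)} .
\end{equation}

For $J\subset\{1,\dots,n-1\}$, let $B_J$ be the product of the $B_k$, $k\in J$, in increasing order. The next lemma is a form of the induction used in \cite{Wu,Ras}.

\begin{lem}\label{reduce}
Let $\mathcal P$ be a class of objects of $\cS_n$ which is closed under isomorphisms, shifts, sums and summands. Suppose that $\mathcal P$ contains every $B_J$, and that $B_kB\in\mathcal P$ if and only if $BB_k\in\mathcal P$. Then $\mathcal P=\cS_n$.
\end{lem}

\begin{proof}
Induct on the length of a word in the $B_k$. By \eqref{moy}, a word with two equal adjacent letters lies in $\mathcal P$, and membership is unchanged by braid moves. Hence non-reduced words lie in $\mathcal P$. By \cite{GP}, braid moves and cyclic permutations turn a reduced word either into a non-reduced word or into one of minimal length in its conjugacy class. In the symmetric group the latter has distinct letters. Commutations and cyclic permutations then put them in increasing order.
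\end{proof}

\subsection{The $\gl_N$ Theory}\label{gln}

Let $N\ge4$. We use the foam construction of $\gl_N$ homology $H_N$ \cite{QR,RW}, reduced modulo $2$, and we ignore overall grading shifts. We need the following facts.

\begin{enumerate}[label=(G\arabic*)]
\item There is a monoidal functor from $\cS_n$ to webs and foams, compatible with adding a strand. It sends $B_k$ to the web with one thick edge, variables to dots, and zip and unzip to the foams of those names \cite{MV,QR}. (This uses the presentation of $\cS_n$ in \cite{EK,Abe}.) Let $W_N(B)$ be the state space of the closed web. It is the space of foams from the identity web to the web of $B$, so there is a natural map
\[ \pi\colon \HH_n(B)=\mathrm{Hom}(R,B)\longrightarrow W_N(B). \]
With a suitable mirror convention, $W_N(\cB(D))$ is the complex computing $H_N(D)$.
\item A circle contributes a factor $\F[y]/(y^N)$. The birth map is the unit, and the death map takes the coefficient of $y^{N-1}$. The endomorphism rings of the webs of $R$ and $B_k$ are nonnegatively graded, with $\F$ in degree $0$.
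\item For $B\in\cS_n$, the zip map $W_N(B\sqcup1)\to W_N((B\sqcup1)B_n)$ is surjective and the unzip map is injective; this is Reidemeister I invariance. Also $\dim W_N((B\sqcup1)B_n)=(N-1)\dim W_N(B)$.
\item $H_N$ is functorial for oriented link cobordisms in $S^3\times[0,1]$. The maps are defined locally on tangles and preserve $i$. This is proved in \cite{ETW,MWW} up to chain homotopy over $\Z$, so it holds over $\F$.
\end{enumerate}

\subsection{The Knot Floer Cube of Resolutions}\label{cube}

We use the planar Heegaard diagrams of \cite{OS,Man}, in the notation of \cite[Section 2]{D2}. There is one $O$ basepoint on each edge, and we may add bivalent vertices, called \emph{insertions}. The middle complex is $C_F(D)$. The unreduced complex $\widetilde C_F(D)$ has an extra split unknot, represented by two basepoints $X_\infty,O_\infty$ in the outer region. Canceling an identity arrow at a crossing replaces the two resolutions by the crossing itself. Doing so everywhere gives the link Floer complex.

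At a complete resolution $S$, the summand of $\widetilde C_F(D)$ is the Floer complex $Y(S)$ of the singular link, tensored with the Koszul complex on the $L(v)$. For a set $W$ of vertices, take the product of the edges entering $W$ from outside plus the product of those leaving $W$. Let $I_S\subset\F[U_e]$ be the ideal generated by these binomials. We need the following facts.

\begin{enumerate}[label=(F\arabic*)]
\item $\widetilde C_F(D)$ has gradings $(i,j,p)$, where $i$ is as above, $p=-A$ and $j-i=M-2A$ up to constants. The component $d_r$ of the differential has degree $(r,r-1,0)$. If $S$ has $c$ components, then $H_*(Y(S))$ is $\F[U_e]/I_S$ tensored with an exterior algebra on $c$ generators of $j$-degree $1$. Its lowest generator has $j=0$, and it has the same $p$-degree as the corresponding generator of $\cB(D)$. See \cite{OS} and \cite[Sections 2 and 4]{Man}.
\item Isotopies and handleslides which do not move the curves at the resolved crossings induce equivalences of cube complexes. These are filtered with respect to each such crossing, and they extend the usual transition maps. After two handleslides, adding an insertion replaces a complex $C$ by the cone of
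\[ C[U']\,\xi\xrightarrow{\ U_e+U'\ }C[U']. \]
The braidlike Reidemeister II moves and the six-crossing Reidemeister III move are realized by such operations inside a disc, when only the crossings outside the disc are resolved. See \cite[Lemmas 4.3--4.5]{D2}.
\item A positive crossing and its smoothing are described by the same curves. The $X$ basepoints are at $A_0,A^+$ for the crossing and at the two points $B$ for the smoothing. These four points occupy the four corners at an intersection point $x'$. The inclusion of the smoothing into the cube, followed by the cancellation at this crossing, kills the generators containing $x'$ and fixes the others. See \cite[Section 2.1]{D2}.
\end{enumerate}

\section{A Sufficient Condition for Functoriality}

For each $n$, let $G$ be an additive graded functor from $\cS_n$ to bounded complexes of $p$-graded vector spaces, with homological grading $j$. Filtering $G(\cB(D))$ by $i$ gives a spectral sequence.

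\begin{thm}\label{criterion}
Suppose there is a natural isomorphism $H_*(G(B))\cong\HH(B)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Rotation is induced by natural quasi-isomorphisms $G(BB')\leftarrow G(B,B')\to G(B'B)$, for some additive bifunctor $G(-,-)$.
\item The identification $\HH(B\sqcup1)=\HH(B)[y]\otimes\Lambda[\theta_{n+1}]$ is induced by a natural, $y$-linear identification $G(B\sqcup1)=G(B)[y]\otimes\Lambda[\theta_{n+1}]$.
\item There is a natural splitting $G=G'\otimes\Lambda[\vartheta]$ in which $\vartheta$ induces $\omega_0$.
\end{enumerate}
Then the spectral sequence of $\vartheta G(\cB(D))$ has $E_2=H_H(D)$, and from that page on it is functorial for cobordisms of knots. Two cobordisms of the same genus which agree on $H_N$ for all large $N$ induce the same morphism. The same holds after $\cB(D)$ is replaced by the cone of an edge variable.
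\end{thm}

We will define the morphism using a movie of closed braids. As in \cite{BHL}, it is then enough to show that the map on $E_2$ does not depend on the movie. We deduce this from (G4), following Rasmussen's principle \cite{Ras} that $H_N$ recovers HOMFLY-PT homology when $N$ is large.

\subsection{Resolving the $\gl_N$ State Spaces}

For $N\ge0$, let $\omega_N=\sum_kx_k^N\theta_k$, acting on $\Gamma(B)$ by multiplication. By \eqref{genrot}, it commutes with rotation. Given $J$, define for $1\le k\le n$
\[
\lambda_k=\begin{cases}(x_k+x_{k+1})(\theta_1+\dots+\theta_k),&k\in J,\\ \theta_1+\dots+\theta_k,&k\notin J.\end{cases}
\]
The unzip map $B_J\to R$ identifies $\Gamma(B_J)$ with $\K\otimes\Lambda[\theta]$.

\begin{lem}\label{lattice}
The map $\rho$ is injective, and its image is preserved by every $\omega_N$. For $B_J$ the image is $R\otimes\Lambda[\lambda_1,\dots,\lambda_n]$.
\end{lem}

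\begin{proof}
In $B_J$, let $z_k$ be the variable on the $k$th strand between the positions of $B_{k-1}$ and $B_k$, so that $z_1=x_1$. The relations are
\begin{equation}\label{coxeter}
z_k+x_{k+1}=x_k'+z_{k+1},\qquad z_kx_{k+1}=x_k'z_{k+1}\qquad(k<n),
\end{equation}
together with $z_k=x_k'$ for $k\notin J$. Put $u_k=\sum_{l\le k}(x_l+x_l')$. Put $\ell_k=x_k'+x_{k+1}$ for $k\in J$, and $\ell_k=1$ otherwise. Solving the linear relations gives $z_k=x_k'+u_k$ and
\[ B_J=\F[x,x']/(u_1\ell_1,\dots,u_n\ell_n). \]
This is a complete intersection, since it has dimension $n$. Its Koszul resolution maps to the Koszul resolution of $R=\F[x,x']/(u_k)$ by multiplying the $k$th generator by $\ell_k$. Both differentials vanish on tensoring with $R$, and $u_k$ corresponds to $\theta_1+\dots+\theta_k$. So $\rho$ is injective on $\HH(B_J)$, with the stated image.

Summation by parts gives $\omega_N=\sum c_k\lambda_k$. Here $c_n=x_n^N$, and for $k<n$ the coefficient $c_k$ is $x_k^N+x_{k+1}^N$, divided by $x_k+x_{k+1}$ if $k\in J$. These are polynomials, so $\omega_N$ preserves the image. Lemma \ref{reduce} gives the general case.
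\end{proof}

The next lemma is a version of Rasmussen's construction \cite{Ras} for foams over $\F$.

\begin{lem}\label{resolution}
For $N\ge4$, the map $\pi$ intertwines $\rot\colon\HH_n(B_kB)\to\HH_n(BB_k)$ with rotation of the closed web. For every $B\in\cS_n$, the sequence
\[ 0\to\HH_0(B)\xrightarrow{\omega_N}\cdots\xrightarrow{\omega_N}\HH_n(B)\xrightarrow{\ \pi\ }W_N(B)\to0 \]
is exact.
\end{lem}

\begin{proof}
The first claim compares two natural transformations out of the functor $\mathrm{Hom}(R,B_k\,\cdot\,)$, which is represented by $B_k$. By the Yoneda lemma it suffices to compare them on the universal element of $\mathrm{Hom}(R,B_kB_k)$. This is the only nonzero element of lowest degree. By (G2), the same is true of its image in $W_N(B_kB_k)$. So both are fixed by rotation.

By Lemma \ref{reduce}, it remains to prove exactness for $B_J$. The polynomial $c_k$ involves only $x_k$ and $x_{k+1}$. It is monic in $x_k$, of degree $N-1$ if $k\in J$ and $N$ otherwise. Hence the $c_k$ form a regular sequence, and $(\HH(B_J),\omega_N)$ has homology only in the top degree, of dimension $N^{n-|J|}(N-1)^{|J|}$. By (G3), this is $\dim W_N(B_J)$.

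For $J=\emptyset$, the map $\pi$ is the quotient $R\to R/(x_1^N,\dots,x_n^N)$. In general, (G3) shows that $W_N(R)\to W_N(B_J)$ is surjective and $W_N(B_J)\to W_N(R)$ is injective. By naturality, $\pi$ is surjective and kills the image of $\omega_N$. The dimension count finishes the proof.
\end{proof}

\subsection{Movies}\label{movies}

In HOMFLY-PT homology a circle carries a whole polynomial ring, and there is no analog of the coefficient of $y^{N-1}$. To remove a circle, we first tie its variable to another one by a Koszul factor, as in the pointed theories of \cite{BLS}.

\begin{defn}
A \emph{marked diagram} is a braid word with finitely many distinct points on its edges, called \emph{marks}, and a set of pairs of marks which form a forest. One mark $o$ is the base mark. For a marked diagram, $\cB(D)$ is the complex of the braid word tensored with an exterior algebra having one generator $\eta_{ab}$ for each pair $\{a,b\}$. We set $d\eta_{ab}=U_a+U_b$ and give $\eta_{ab}$ degree $(i,j,p)=(-1,0,1)$.
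\end{defn}

Unpaired marks other than $o$ may be added or forgotten freely. Each of the following moves gives a chain map between the complexes $\HH(\cB(D))$.

\begin{enumerate}
\item \emph{Relation.} Delete or insert a subword $\sigma_k^{\pm1}\sigma_k^{\mp1}$, a commutator of distant generators, or the six-crossing relator. The subword may carry marks. To delete it, first slide these marks to its beginning. By \eqref{slide}, sliding $a$ across a crossing is realized by the chain isomorphism $1+h\sum_b\partial/\partial\eta_{ab}$. Then apply a homotopy equivalence from the complex of the subword to $R$. To insert the subword, reverse these steps.
\item \emph{Rotation.} Carry one letter or one mark around the closure. The map is $\rot^{\pm1}$.
\item \emph{Saddle.} Append a letter $\sigma_k$. The map is induced by the inclusion of $R$ in $B_k\to R$.
\item \emph{Birth.} Add a last strand. The map is multiplication by $\theta_{n+1}$.
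\item \emph{Doubling.} Put a new mark $b$ next to a mark $a$, and pair them. The map is multiplication by $\eta_{ab}$.
\item \emph{Death.} Remove a crossingless last strand whose only mark $b\ne o$ belongs to exactly one pair $\{a,b\}$. The map sets $\theta_{n+1}=\eta_{ab}=0$ and $y=U_a$.
\end{enumerate}

Moves (1) and (2) allow marks to travel along the link. We never pass one mark through another. A \emph{positive stabilization} is a birth followed by the saddle $\sigma_n$. A \emph{negative destabilization} of $\beta\sigma_n^{-1}$ is the following sequence. Add a mark on strand $n$ just before the last crossing and double it. Move the new copy forward to the beginning of strand $n+1$. Append $\sigma_n$, delete $\sigma_n^{-1}\sigma_n$, and perform a death. In both cases all other marks are kept off the kink. The two critical points cancel, so each trace is the trace of an isotopy realizing a Markov move.

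By Lemma \ref{resolution}, $\pi$ is a quasi-isomorphism from $(\HH(\cB(D)),d+\omega_N)$ to $W_N(\cB(D))$. Following it by the coefficient of the product of all the $\eta_{ab}$ gives
\[ \kappa\colon H_*(\HH(\cB(D)),d+\omega_N)\longrightarrow H_N(D). \]
This is an isomorphism when there are no pairs.

\begin{lem}\label{intertwine}
The map of each move commutes with every $\omega_N$. For $N\ge4$, the map $\kappa$ intertwines it with the $\gl_N$ map of the trace of the move.
\end{lem}

\begin{proof}
The first claim follows from naturality and \eqref{genrot} for (1), (2), (3) and (5), and from the formulas for (4) and (6). The second is immediate for (4) and (5), and it follows from Lemma \ref{resolution} for (2).

In (1), a slide does not change the coefficient of the product of all the $\eta_{ab}$. Our equivalence and the Reidemeister map are both homogeneous homotopy equivalences from the complex of the subword to the identity web. By (G2) they are homotopic.

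In (3), the $\gl_N$ map is the inclusion composed with a homogeneous endomorphism of the two-strand identity web, that is, with a polynomial in dots. After closing a strand and precomposing with a birth, we get the map of an isotopy. This is an isomorphism, so the polynomial is $1$.

For (6), let $C$ be $W_N$ applied to the complex of the diagram after the death. Applying $\pi$ to the first $n$ strands replaces the source by $C[y]\otimes\Lambda[\theta,\eta]$, with differential
\[ d+(y+U_a)\,\partial/\partial\eta+y^N\theta. \]
Our map sets $\theta=\eta=0$ and $y=U_a$. It must be compared with the coefficient of $\eta\theta y^{N-1}$. Define a homotopy which sends $\theta f$, for $f\in C[y]$, to the quotient of $f$ on division by $y^N$, evaluated at $y=U_a$. Let it vanish on $f$, $\eta f$ and $\eta\theta f$. Its commutator with the differential sends $f$ to $f(U_a)$, sends $\eta\theta f$ to the coefficient of $y^{N-1}$ in $f$, and kills $\theta f$ and $\eta f$. This is the sum of the two maps.
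\end{proof}

Filtering $(\HH(\cB(D)),d+\omega_N)$ by $j$ gives a spectral sequence, which we call the \emph{$N$-sequence}. Its first page is the $d$-homology. Its $r$th differential raises $j$ by $r$ and $p$ by $rN$.

\begin{lem}\label{stab}
Positive stabilization and negative destabilization induce isomorphisms on $d$-homology.
\end{lem}

\begin{proof}
By filtering, we may assume that the two diagrams have no pairs. By Lemma \ref{intertwine} and (G4), the $N$-sequence of the mapping cone converges to zero for every $N\ge4$. Its first page is independent of $N$, bounded in $j$, and bounded below in $p$. A nonzero homogeneous class of maximal $j$ would be a permanent cycle, and for large $N$ no differential could hit it. So the first page vanishes.
\end{proof}

A \emph{movie} is a finite sequence of moves (1)--(6) and inverses of these two Markov moves.

\begin{lem}\label{exist}
Let $\Sigma$ be a cobordism between two braid diagrams of knots, and let $\gamma\subset\Sigma$ join their base marks. Then $(\Sigma,\gamma)$ is isotopic relative to the boundary to the trace of a movie in which $o$ traces $\gamma$. The first and last diagrams have no pairs.
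\end{lem}

This is a variant of the braiding theorem of Hughes \cite{Hug}. Since we need a restricted list of moves, we give a proof.

\begin{proof}
We first show that the trace of an ambient isotopy $\varphi_t$ between closed braids $L_0$ and $L_1$ is isotopic, relative to the boundary, to the trace of a sequence of braid isotopies and Markov moves.

Add to $L_0$ two hyperbolic knots with trivial symmetry group, distinct from each other and from the components of $L_0$. There are infinitely many such knots \cite{BL}. By \cite{My}, we can add one more component so that the resulting link $L_0^+$ is hyperbolic. At least one of the two asymmetric components is distinct from all other components. By Mostow rigidity, a symmetry of $L_0^+$ is isotopic to one of finite order. This preserves the asymmetric component, and a finite order symmetry of such a knot is the identity. So every symmetry of $L_0^+$ is isotopic to the identity through symmetries.

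Alexander's algorithm braids the added components without moving the others. We may therefore assume that $L_0^+$ and $\varphi_1(L_0^+)$ are closed braids. Markov's theorem gives an isotopy $\psi_t$ between them made of braid isotopies and Markov moves. Its restriction to $L_0$ has the same form. Since $\psi_1^{-1}\varphi_1$ is a symmetry of $L_0^+$, we can prolong $\psi_t$ by an isotopy preserving $L_1$ so that $\psi_1=\varphi_1$. The two paths now differ by an element of $\pi_1\mathrm{Diff}^+(S^3)=\pi_1SO(4)$; see \cite{Hat}. This group is generated by a full rotation about the axis, which is a braid isotopy. This proves the claim.

Now make $\gamma$ monotone, which is possible because it is an arc in a $4$-manifold. Put $\Sigma$ in Morse position away from $\gamma$, with births below saddles and saddles below deaths. Since $\Sigma$ is connected, we may order the saddles so that the first ones merge all the new circles into the knot. Call the resulting level $K''$.

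A neighborhood of any oriented band is diffeomorphic to the standard neighborhood of the band which creates $\sigma_k$. Put it in that position and braid the rest of the link by Alexander's algorithm, as in \cite[Section 3.1]{Hug}. The disc of a birth or death can likewise be made the standard disc of a last strand. What remains between the critical points are isotopies between closed braids, and these have been treated above.

It remains to supply the pairs. From each circle that dies, run a monotone arc down to $K''$, keeping the arcs disjoint from each other and from $\gamma$. Number their endpoints $b_1,\dots,b_m$ in order along $K''$, starting from $b_0=o$. At this level, create each $b_l$ by doubling $b_{l-1}$ and moving it into place. Let the marks follow the arcs, and perform the deaths in the order $b_m,\dots,b_1$.
\end{proof}

\subsection{Independence of the Movie}

Let $\wri$ be the writhe, and normalize the gradings by
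\[ i'=i-\tfrac12(n-\wri),\qquad j'=j-\tfrac12(n+\wri),\qquad p'=p+\tfrac12(n-\wri). \]
Moves (1) and (2) have degree zero. A saddle has degree $\frac12(1,-1,-1)$. A birth has degree $-\frac12(1,-1,-1)$, and so does a doubling together with a death. So a movie of genus $g$ between knot diagrams without pairs has degree
\begin{equation}\label{degree}
(i',j',p')=(g,-g,-g).
\end{equation}
Its map on $\widetilde H_H$ is $\F[U]$-linear, because each move commutes with $U_o$ up to homotopy.

\begin{lem}\label{detect}
Consider two movies of the same genus between knot diagrams $D$ and $D'$ without pairs. If their traces induce the same map on $H_N$ for all large $N$, then the movies induce the same map $H_H(D)\to H_H(D')$.
\end{lem}

\begin{proof}
Let $\delta\colon\widetilde H_H(D)\to\widetilde H_H(D')$ be the sum of the two maps. Choose $C$ so that both free $\F[U]$-modules have bases in $p$-degrees between $-C$ and $C$.

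In either module, $\ker\omega_N$ is a graded direct summand, because the quotient by it is torsion-free. It is therefore generated in degrees at most $C$. The contraction $\iota=\partial/\partial\theta_1$ acts naturally on $\HH$, and $\iota\omega_N+\omega_N\iota=x_1^N$. So $U^N$ kills $\ker\omega_N/\operatorname{im}\omega_N$, which consequently lies in degrees between $-C$ and $N+C$. For $N>2C$ there is no room for higher differentials, and this quotient is the last page of the $N$-sequence.

By Lemmas \ref{intertwine} and \ref{stab}, both movies give morphisms of $N$-sequences which converge to the same map on $H_N$. They shift $j$ equally, by \eqref{degree}. Hence $\delta(\ker\omega_N)\subset\operatorname{im}\omega_N$ for large $N$. But $\operatorname{im}\omega_N$ vanishes in degrees below $N-C$, while $\ker\omega_N$ is generated in degrees at most $C$. So $\delta$ vanishes on $\ker\omega_N$. In particular $\delta\omega_N=0$ for all large $N$.

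Let $e_k$ be the elementary symmetric polynomials in $x_1,\dots,x_n$. For every $N\ge0$,
\[ e_n\omega_N=\sum_{k<n}e_k\,\omega_{N+n-k}. \]
On homology each $e_k$ acts as a polynomial in $U$, and $e_n$ acts as $U^n$, which is injective. Descending induction on $N$ gives $\delta\omega_0=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Moves (1), (3) and (5) are maps of complexes in $\cS_n$, so we can apply $G$ to them. Move (2) lifts to a zigzag by (a). Moves (4) and (6) lift by (b), using the same formulas. All the lifts are filtered up to the appropriate shift. By Lemma \ref{stab}, the two Markov moves are invertible on $E_r$ for $r\ge2$. So every movie gives a morphism between the spectral sequences of the complexes $G(\cB(D))$, from the second page on.

By (c), the spectral sequence of $\vartheta G(\cB(D))$ is a direct summand, with second page $H_H(D)$. The morphism preserves this summand on the second page, and hence on all later pages. A morphism of spectral sequences is determined by its second page. So Lemmas \ref{exist} and \ref{detect}, together with (G4), give a well-defined morphism for each isotopy class of cobordisms, determined as stated by the $\gl_N$ maps. Empty movies give identities, and concatenation gives composition.

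For the reduced version, carry one more generator $\eta_o$ through the movie, with $d\eta_o=U_o$. It enters the slides of $o$ in the same way as the $\eta_{ob}$. The second page is now $H_H(D)/U$, and the map on it is induced by the map on $H_H(D)$.
\end{proof}

\section{The Proof of Functoriality}

We will find a functor $G$ which satisfies the conditions of Theorem \ref{criterion} and computes the knot Floer cube. With twisted coefficients the cube spectral sequence collapses \cite{OS}, and its vertices are related to twisted traces of Soergel bimodules \cite{Gil,BPRW}. We use this idea with one twisting variable for each strand. The collapse then takes place over a ring in which the twisting can be undone.

\subsection{The Twisted Complex}

A \emph{cut} of $D$ is a row of $n$ insertions, one on each strand. We put one cut on the closing arcs, and sometimes a second cut elsewhere. For each insertion $v$ of a cut, choose a point inside the $\alpha$ disc of $v$ and outside all $\beta$ discs. Weight each domain by $t_v$ to the power of its multiplicity at this point.

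Let $\cO$ be the localization of $\F[t_v]$ at the ideal generated by the $t_v+1$. Put $P=\cO[U_e]$ and $\tau=\prod t_v$. We obtain free complexes $C^t(D)$ and $Y^t(S)$ over $P$, which specialize to $\widetilde C_F(D)$ and $Y(S)$ at $t=1$. At an insertion of a cut we now set $Q(v)=t_vU_{out}+U_{in}$. Statement (F2) holds for these complexes with the same proof, provided that no curve is moved across a twisting point.

Let $\cM(S)$ be the image of $P/(L,Q)$ in its localization at the product of the edge variables. It can be described in terms of bimodules, as follows.

\begin{defn}
For $B\in\cS_n$, take the submodule of $B[x_1^{-1},\dots,x_n^{-1}]$ generated by $B$ under the operators $t_k=x_k'/x_k$ and their inverses. Its extension of scalars to $\cO$ is $\cM(B)$. Define $\cM(B,B')$ in the same way from $B\otimes_\F B'$, inverting all $x_k$ and $y_k$ and using the operators $t_k=y_k'/x_k$ and $s_k=x_k'/y_k$.
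\end{defn}

The operators are invertible because $x_1\cdots x_n=x_1'\cdots x_n'$ on $B$. Both constructions are additive functors. They give $\cM(S)$ when $S$ has one cut or two cuts, respectively. Zip maps remain injective and unzip maps remain surjective.

\begin{lem}\label{vertex}
With one or two cuts, the summand of $C^t(D)$ at $S$ has homology $\cM(S)$, concentrated in $j=0$.
\end{lem}

\begin{proof}
Let $S$ have edge set $E$, vertex set $V$ and $c$ components. We bound the length of the complex and then the dimension of its support.

Up to a constant, an integer function on $V$ is the sum of the indicator functions of its superlevel sets, and their coboundaries add without cancellation. So $I_S$ contains the binomial of every coboundary. Thus $\F[U_e]/I_S$ is the ring of the monoid generated by the edges in $H^1(S;\Z)$. A point in the cone of this monoid is a nonnegative combination of linearly independent edges. Such edges extend to the complement of a spanning forest, which is an integral basis. So the monoid is saturated. By Hochster's theorem \cite[Theorem 6.3.5]{BH}, its ring is Cohen--Macaulay, and it therefore has projective dimension $|V|-c$ over $\F[U_e]$.

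By (F1), setting all $U_e=0$ in $Y(S)$ leaves homology only in degrees $0\le j\le|V|$, of rank one in degree $0$. After canceling units, $Y^t(S)$ is therefore a free complex in these degrees, with one generator in degree $0$. There are $|E|-|V|$ elements $L(v)$. So the summand at $S$ is equivalent to a free complex in degrees $0\le j\le|E|$, and its lowest homology has the form $P/I$.

Counting discs which cover the $X$ (or $XX$) at a vertex $v$ exactly once gives a null-homotopy of $Q(v)$. Its two terms are the weights of the $\alpha$ and $\beta$ boundary degenerations \cite[Theorem 5.5]{OSL}. The same count at $X_\infty$, ignoring $O_\infty$, gives a null-homotopy of $1+\tau$. So the homology is killed by the $L(v)$, the $Q(v)$ and $1+\tau$.

Suppose there are $m$ twisting variables. On the common zero set of these elements, the two outgoing values at each $4$-valent vertex are a permutation of the two incoming values. Fix these permutations. Then the $m$ values just after the cuts determine all edge values. Suppose that $a$ of them vanish. The other $m-a$ values determine $m-a$ twisting variables, and if $a>0$ the remaining ones satisfy the relation $\tau=1$. So the zero set has dimension at most $m$, and the part where some $U_e$ vanishes has smaller dimension. That is, these sets have codimension at least $|E|$ and $|E|+1$.

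Over a regular ring, a free complex of length at most $|E|$ whose homology is supported in codimension at least $|E|$ is a resolution; this is the acyclicity lemma \cite[Section 1.4]{BH}. So the homology is $P/I$. By the Auslander--Buchsbaum formula its associated primes have height at most $|E|$, and so none contains a $U_e$. Hence $P/I$ is a quotient of $\cM(S)$.

For the converse, write $H_0(Y^t(S))=P/I_0$, so that $I=I_0+(L)$. Put $P'=P[U_e^{-1}]/(Q)$. Any two generators are joined by a domain which avoids the $X$ basepoints. It is unique up to differences of $\alpha$ and $\beta$ components containing the same $X$, and these have weight $1$ in $P'$. After rescaling generators, $Y^t(S)\otimes P'$ is therefore the tensor product over $\F$ of $P'$ with the specialization of $Y(S)$ at $U_e=1$. By (F1), that specialization has $H_0=\F$. Thus $P'/I_0P'\cong P'$, so $I_0P'=0$ and $I$ vanishes in $\cM(S)$.
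\end{proof}

Consider a complex with gradings $(i,j)$ and differential $\sum_{r\ge0}d_r$, where $d_r$ has degree $(r,r-1)$. Call it \emph{pure} if its $E_1$ page lies in $j=0$. For a pure complex $C$, let $C_{\ge0}$ be the span of the elements with $j>0$ and the $d_0$-cycles with $j=0$. This is a subcomplex, and the maps
\begin{equation}\label{trunc}
C\longleftarrow C_{\ge0}\longrightarrow (E_1(C),d_1)
\end{equation}
are filtered chain maps which induce isomorphisms on $E_1$. They are natural for filtered maps which preserve $j-i$.

\begin{lem}\label{edges}
The complex $(E_1(C^t(D)),d_1)$ is isomorphic over $P$ to $\cM(\cB(D))$. The corresponding statement holds for two cuts.
\end{lem}

\begin{proof}
Let $S$ and $S'$ differ at one crossing, which is singular in $S$ and smoothed in $S'$. The cone of the edge map is equivalent to the complex in which this crossing is unresolved. Counting discs through $A_0$ shows that $z$ is null-homotopic there. So $z$ kills the cokernel of the edge map on $E_1$. Both $\cM(S)$ and $\cM(S')$ surject onto $R$, by smoothing all crossings and setting $t=1$, and $z$ is nonzero in $R$.

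For a positive crossing, (F1) shows that the edge map sends $1$ to an element $u\in\cO$. If $u$ were not a unit, the cokernel would surject onto $R$, which is impossible. For a negative crossing, the edge map sends $1$ to an element $z'$ of degree one. Then $z=uz'$ for some $u\in\cO$, and mapping to $R$ shows that $u$ is a unit. So each edge map is a unit times the zip or unzip map.

Orient all edges of the cube toward the smoothing, and invert the units on the zip edges. In each square, the composite of the standard maps has image isomorphic to $\cM(S'')$, where $S''$ is the corner with both crossings smoothed. Since $d_1^2=0$, the products of units along the two oriented paths agree on $\cM(S'')$. They then agree at every smoother resolution too. So the product along an oriented path from the fully singular vertex to $S$ is a well-defined automorphism of $\cM(S)$. Rescaling by these automorphisms removes all the units.
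\end{proof}

Define
\[ G(B)=\cM(B)\otimes\Lambda[\theta_1,\dots,\theta_n],\qquad \partial\theta_k=t_k+1. \]
Tensor \eqref{trunc} with the Koszul complex on the $t_k+1$. Since $C^t(D)$ is free over $\cO$, we get filtered maps
\begin{equation}\label{model}
\widetilde C_F(D)\longleftarrow C^t(D)\otimes\Lambda[\theta]\longleftarrow C^t(D)_{\ge0}\otimes\Lambda[\theta]\longrightarrow G(\cB(D)).
\end{equation}
They are linear over the edge variables, and they induce isomorphisms on $E_1$.

\subsection{The Conditions of Theorem \ref{criterion}}

\begin{lem}\label{conditions}
The functor $G$ satisfies the hypotheses of Theorem \ref{criterion}.
\end{lem}

\begin{proof}
Let $G(B,B')$ be the Koszul complex on $\cM(B,B')$ with $\partial\theta_k=t_k+1$ and $\partial\phi_k=s_k+1$. The quotient $B\otimes_\F B'\to BB'$ gives a natural map $G(B,B')\to G(BB')$. By Lemma \ref{vertex}, the Floer complex with two cuts resolves $\cM(B,B')$, and its specialization at $s=1$ resolves $\cM(BB')$. So this map is a quasi-isomorphism, and likewise so is the map to $G(B'B)$.

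Extension of scalars to $\cO$ does not affect these Koszul homologies, so we may ignore it. Localization gives a natural map $\rho'\colon H_*(G(B))\to\Gamma(B)$. On $B^w\otimes_\F(B')^{w^{-1}}$ we have $s_{w^{-1}(k)}=t_k^{-1}$, so the elements $\theta_k+t_k\phi_{w^{-1}(k)}$ are cycles. It follows that our zigzag is also given by \eqref{genrot} on $\Gamma$.

We claim that $\rho'$ is injective and has the same image as $\rho$. By Lemma \ref{reduce}, it suffices to treat $B_J$. Put $\tau_k=t_1\cdots t_k$. After inverting the $x_k$, we can solve the quadratic relations in \eqref{coxeter}, obtaining $z_k=x_k'/\tau_k$. The remaining relations become $(\tau_k+1)\ell_k=0$, where $x_k'=t_kx_k$. Consider the ring
\[ \F[x,t^{\pm1}]/\big((\tau_1+1)\ell_1,\dots,(\tau_n+1)\ell_n\big). \]
It has one component for each $I\subset J$, given by $x_{k+1}=t_kx_k$ for $k\in I$ and $\tau_k=1$ for $k\notin I$. Each has dimension $n$, and no $x_k$ vanishes identically on it. So the ring is a complete intersection in which the $x_k$ are not zero divisors, and it is therefore $\cM(B_J)$. The computation of Lemma \ref{lattice} now applies with $\tau_k+1$ in place of $u_k$, because $\tau_k+1\equiv\sum_{l\le k}(t_l+1)$ modulo the square of the ideal $(t_1+1,\dots,t_n+1)$. It gives the same image $R\otimes\Lambda[\lambda_1,\dots,\lambda_n]$, which proves the claim.

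Thus $\rho^{-1}\rho'$ is a natural isomorphism satisfying (a). Condition (b) holds because $\cM(B\sqcup1)=\cM(B)[y]$, with $t_{n+1}=1$. For (c), let $\vartheta=\sum_k\tau_{k-1}\theta_k$. Then $\partial\vartheta=\tau+1$, which vanishes on $\cM(B)$, and $\vartheta,\theta_2,\dots,\theta_n$ is a basis of exterior generators. On $\Gamma(B)$ we have $t=1$, so $\vartheta$ acts as $\omega_0$.
\end{proof}

\subsection{The Middle and Reduced Versions}\label{middle}

Let $\partial_\infty$ be the operator on the cube complex which counts discs covering the region of $X_\infty,O_\infty$ exactly once, with no weight for $O_\infty$. It is filtered and it raises $j-i$ by one. On $C^t(D)$ we have $d\partial_\infty+\partial_\infty d=1+\tau$, so $\partial_\infty+\vartheta$ is a chain map on $C^t(D)\otimes\Lambda[\theta]$. Also, $\partial_\infty$ sends $C^t(D)_{\ge0}$ into the degrees $j>0$. Hence \eqref{model} intertwines $\partial_\infty$ on $\widetilde C_F(D)$ with $\vartheta$ on $G(\cB(D))$.

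As in \cite[Section 4.5.1]{D2}, handleslides turn the unreduced Heegaard diagram into the middle diagram together with a small pair of circles around $X_\infty,O_\infty$. Counting triangles through this region shows that the handleslides preserve $\partial_\infty$ up to filtered homotopy. The two circles meet in points $\zeta^+$ and $\zeta^-$, where $\zeta^+$ has the higher grading, and the region around them contains an $X$. So the complex becomes
\[ C_F(D)\otimes\langle\zeta^+,\zeta^-\rangle, \]
and $\partial_\infty$ counts only the central bigon from $\zeta^-$ to $\zeta^+$. Its image on every page, and on homology, is that of $C_F(D)\otimes\zeta^+$. This identifies $E^F_r(D)$ with the spectral sequence of $\vartheta G(\cB(D))$. All maps are linear over the edge variables, so the same holds for the cones of $U_o$, which are the reduced complexes.

\begin{proof}[Proof of Theorem \ref{main}]
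Apply Theorem \ref{criterion} and Lemma \ref{conditions}. Only the degree remains. We have $gr_{cube}=i'$, and the formulas
\[ A=\tfrac12-p',\qquad M=2A+j'-i'-1 \]
hold up to constants. By the grading formulas of \cite{OS,Man}, these constants are affine functions of $n$ and the numbers of positive and negative crossings. They vanish for the trivial diagram of the unknot, hence by invariance for all its diagrams, and hence identically. Now \eqref{degree} gives the degree $(0,g,g)$.
\end{proof}

\section{Relationship with the Knot Floer Cobordism Maps}

\subsection{The Elementary Maps}

We recall the maps of \cite[Sections 4, 6 and 7]{Zem}. The $O$ basepoints play the role of $\mathbf w$, and the variables of the $X$ basepoints are zero. We regard the $\mathbf w$-region as a thickened graph traced by the $O$ basepoints.

In the cone of (F2), the quasi-stabilization $S^+$ is the inclusion of $C$, and it starts a new branch of the graph. After setting $U'=U_e$, the map $T^+$ multiplies by $\xi$ and splits a branch, while $T^-$ sets $\xi=0$ and joins two branches. A birth adds a small pair of circles around a new $X$ and $O$, and tensors with $\zeta^+$. A death takes the coefficient of $\zeta^-$. The map of a band in the $\mathbf z$-region counts triangles with a corner at the generator of top Maslov grading. The composite of such maps and isotopy maps depends only on the resulting decorated cobordism \cite[Theorems A and B]{Zem}.

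Given a marked diagram $D$, add insertions so that the marks lie on distinct edges. Let $Z(D)$ be the link Floer complex of the unreduced Heegaard diagram, modulo $U_a+U_b$ for each pair. The pairs form a forest, so this quotient is equivalent to the Koszul complex on the $\eta_{ab}$. Thus \eqref{model} gives an isomorphism
\[ \Psi\colon H_*(Z(D))\longrightarrow H_*(G(\cB(D))). \]

The following observation lets us identify most maps without counting discs.

\begin{lem}\label{rigid}
Let $C$ and $C'$ be pure complexes whose $E_1$ pages are identified with $\cM(\cB(D))$. Consider a zigzag of filtered maps from $C$ to $C'$ which preserve $j-i$, are linear over $P$, and induce isomorphisms on $E_1$. Suppose that on $E_1$ it is given by one homogeneous automorphism of $\cM(S)$ for each resolution $S$, tensored with the identity on the $\eta_{ab}$. Then the map it induces on the Koszul homology for the $t_k+1$ does not depend on the zigzag.
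\end{lem}

\begin{proof}
The module $\cM(S)$ is cyclic, so its automorphism is multiplication by a unit of $\cO$. These automorphisms commute with the surjective unzip maps and the injective zip maps. So all of them are multiplication by the unit $u$ attached to the fully singular resolution. By the naturality of \eqref{trunc}, the zigzag is $u$ times a fixed morphism in the derived category. Since the residue field of $\cO$ is $\Z_2$, the unit $u$ acts as the identity on Koszul homology.
\end{proof}

In particular, $\Psi$ does not depend on the rescaling in Lemma \ref{edges}.

\begin{lem}\label{agree}
Under $\Psi$, adding an insertion by $S^+$ or removing one by $T^-$ is the identity. The moves (1)--(6) correspond, in order, to the maps of the two isotopies, the $\mathbf z$-band map, the birth map, $T^+$, and the death map.
\end{lem}

\begin{proof}
\textbf{Insertions.} By (F2), $S^+$ extends to an equivalence of twisted cubes. So does the map which sets $\xi=0$ and $U'=U_e$. Lemma \ref{rigid} applies to both.

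\smallskip\noindent
\textbf{Relation.} Filter by the $\eta_{ab}$ and by the crossings outside the subword. The complex of the subword is homotopy equivalent to $R$. So for this filtration all the twisted complexes involved are pure, with the $E_1$ page of the shorter word. The algebraic map is filtered, since the correction term of a slide strictly raises the filtration.

On the Floer side, cancel the identity arrows at the inner crossings and apply the Heegaard moves of (F2). We keep any insertion which separates two marks, and carry it along. This equivalence is also filtered, so it agrees with the algebraic one by Lemma \ref{rigid}. The Heegaard moves realize an isotopy supported in a ball which meets the link in a trivial tangle. A diffeomorphism of this pair which fixes the boundary is isotopic to the identity. So their map is that of the isotopy in move (1).

\smallskip\noindent
\textbf{Rotation.} Use one Heegaard diagram containing both the old cut and the new cut. The Floer map is then the identity. By Lemma \ref{edges}, the Koszul complex of the doubly twisted cube is equivalent to the middle term of the zigzag defining the rotation. Setting $s=1$ or $t=1$ in this equivalence recovers $\Psi$ for the old or the new cut, by Lemma \ref{rigid}. So the zigzag corresponds to the identity.

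\smallskip\noindent
\textbf{Saddle.} Add two insertions and handleslide to the diagram of the smoothing in (F3). By Lemma \ref{rigid}, this is compatible with $\Psi$. By the naturality of \eqref{trunc}, move (3) then corresponds to the map described in (F3).

Place the two points $B$ close to $x'$. Take a small translate $\boldsymbol\beta'$ of $\boldsymbol\beta$ in which the curve through $x'$ has been moved across both of them. Then $(\boldsymbol\alpha,\boldsymbol\beta')$ is the diagram of the positive crossing, and $(\boldsymbol\alpha,\boldsymbol\beta,\boldsymbol\beta')$ is a triple for the band which creates it. By \cite[Proposition 11.1]{HHSZ}, for a sufficiently close translate the triangle map with the top generator counts only the small triangles, once each. A small triangle covers at most one of the two points $B$. A domain from a generator containing $x'$ to a generator not containing it has multiplicity one greater at the points $B$ than at $A_0,A^+$. So the small triangle covers a $B$ exactly when the generator contains $x'$. The band map is therefore the map in (F3). (Compare the grid saddle maps of \cite{Sar}.)

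\smallskip\noindent
\textbf{Birth and death.} Remove all insertions on the last strand except the one in the cut. An isotopy across the central region makes its two curves a small pair of circles, with the twisting point in one of the two side bigons. Carry this configuration along the cut to the region of $X_\infty$. It crosses only $\alpha$ curves of insertions, each by a handleslide. This moves the circle and its disc in the complement of the rest of the link, so it does not affect the birth and death maps. The twisted complex is now
\[ C^t(D)[y]\otimes\big(\zeta^+\xrightarrow{\ 1+t_{n+1}\ }\zeta^-\big). \]
Taking the coefficient of $\zeta^-$ and setting $t_{n+1}=1$ is an equivalence onto $C^t(D)[y]$. By Lemma \ref{rigid}, we may use it to compute $\Psi$. The Koszul cycles $\zeta^++\zeta^-\theta_{n+1}$ and $\zeta^-$ show that $\Psi$ sends $\zeta^+$ to $\theta_{n+1}$ and $\zeta^-$ to $1$. This gives the formulas (4) and (6).

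\smallskip\noindent
\textbf{Doubling.} Put $a$ and $b$ on the two sides of a new insertion. The element $\xi+\eta_{ab}$ is a cycle. It maps to $\xi$ in the quotient by $U_a+U_b$, and to $\eta_{ab}$ when the insertion is removed. So $T^+$ corresponds to (5).
\end{proof}

\subsection{The Decorated Cobordism}

\begin{proof}[Proof of Theorem \ref{zemke}]
Choose a movie as in Lemma \ref{exist}. Each of its moves gives a map on $H_*(G(\cB(D)))$ which is filtered up to a shift. So do the inverse Markov moves, since the Markov moves are isomorphisms on $E_2$. The composite $\Phi$ raises the filtration by $g$, and its associated graded map is the map of the movie on $E_\infty$.

By Lemma \ref{agree}, each move (1)--(6) is a composite of Zemke's elementary maps. We check that the same is true of an inverse Markov move. Before the Markov move, select the marks, together with one $O$ on each unmarked component, and regard the other basepoints as added by $S^+$. The surface is a union of cylinders. Its $\mathbf w$-region consists of one strip for each selected point, together with half-discs at the outgoing end. So, up to maps $S^+$ at both ends, the Markov move is an isotopy map. Since $T^-S^+$ is the identity, its inverse consists of maps $T^-$, the reverse isotopy, and maps $S^+$.

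Begin with the doubly pointed knot $K$ and add the other basepoints by $S^+$. At the end, remove the extra basepoints by $T^-$. Then $\Psi^{-1}\Phi\Psi$ is Zemke's map for a decoration of $\Sigma$, together with the product cylinder on the extra unknot. At each stage, two basepoints are joined by the graph traced so far exactly when their variables have been identified. We apply $T^-$ only to remove an unmarked basepoint, so it never creates a cycle. A death removes a basepoint which is joined to a surviving one. The graph is therefore a tree containing $\gamma$, and it meets the boundary only at the ends of $\gamma$. Its neighborhood is isotopic to a neighborhood of $\gamma$.

By Section \ref{middle}, the birth of the extra unknot identifies $\HFK^-(K)$ with the filtered summand $\vartheta H_*(G(\cB(D)))$. This birth takes place away from $\Sigma$, so it commutes with the cobordism map. Hence $F_{\Sigma,\gamma}$ is the restriction of $\Phi$ to this summand, which proves the theorem for $\HFK^-$. For $\widehat{\HFK}$, set $U_o=0$ on the Floer side and carry $\eta_o$ on the algebraic side.
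\end{proof}

Corollary \ref{compare} follows at once from Theorems \ref{main}(b) and \ref{zemke}.

\begin{proof}[Proof of Corollary \ref{ribbon}]
Let $\overline\Sigma$ be the reverse of the ribbon concordance $\Sigma$. Then $\overline\Sigma\circ\Sigma$ is the product cylinder with trivial spheres tubed on, and the neck-cutting argument of Levine and Zemke \cite{LZ} shows that it induces the identity on $H_N$; see \cite{CGL,Kang}. The neck-cutting relation is integral, so this holds over $\F$. By Theorem \ref{main}, $E_r(\overline\Sigma)E_r(\Sigma)$ is the identity for every $r\ge2$. Both morphisms have degree zero, which gives the splitting. Finally, each side of the stated inequality is twice the sum of the ranks of the differentials in the corresponding reduced spectral sequence.
\end{proof}

\end{document}
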